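\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathbb{F}}

\begin{document}

\title{Sobolev isomorphisms between factors associated to subfactor planar algebras.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The factors $M_k$ that Guionnet, Jones and Shlyakhtenko associate to a subfactor planar algebra carry a natural scale of Sobolev spaces $H^\theta$. For planar algebras of any depth and all $\theta,\theta'<1$, we determine when two such factors, or one of them and an interpolated free group factor, admit an isomorphism of class $H^\theta$ with inverse of class $H^{\theta'}$. The answer depends only on the numbers $r_k=1+2\delta^{-2k}(\delta-1)I$, which become complete invariants although the factors are all abstractly isomorphic. The range $\theta<1$ is optimal, because the trace of a projection in $H^1$ is an integer combination of Perron--Frobenius weights. As an application, in finite depth the critical exponent for isomorphisms $M_k\to M_{k+1}$ is the reciprocal of the index.
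\end{abstract}
\maketitle

\section{Introduction.}

Let $\mathcal P$ be a subfactor planar algebra of index $\delta^2>1$, and let $M_k=M_k(\mathcal P)$ be the factors of \cite{GJS10}. Let $\mu$ be the Perron--Frobenius weight on the principal graph (the dual one if $k$ is odd), with $\mu(*)=1$, and put
\[
I=\tfrac12\sum_v\mu(v)^2\in[1,\infty],\qquad r_k=1+2\delta^{-2k}(\delta-1)I .
\]
Guionnet, Jones and Shlyakhtenko \cite{GJS11} proved that $M_k\cong L(\FF(r_k))$ in finite depth; see also \cite{KS}. Hartglass \cite{Har13} extended this to infinite depth. OpenAI \cite{OAI} has since shown that all interpolated free group factors are isomorphic, so the von Neumann algebra $M_k$ does not remember $r_k$. In this paper we prove the isomorphism theorem in a finer category, where $r_k$ is a complete invariant, and we find the exact regularity at which it fails.

The diagrams in $M_k$ are filtered by the number of strings on top. Orthogonalizing this filtration gives a number operator $\NN$ and Sobolev spaces $H^\theta=\operatorname{Dom}\NN^{\theta/2}$. The same applies to polynomials in a semicircular system generating $L(\FF_n)$, $2\le n\le\infty$. Both are examples of the \emph{graph factors} of \S\ref{s:graph}. A graph factor $M$ has a dense algebra of polynomials, a parameter $r(M)\in(1,\infty]$, and a group of weights $\Lambda(M)\subset\mathbb R$. One has
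\[
r(M_k)=r_k,\quad \Lambda(M_k)=\delta^{-k}\sum_v\mathbb Z\mu(v),\qquad r(L(\FF_n))=n,\quad \Lambda(L(\FF_n))=\mathbb Z,
\]
and $L(\FF(r))$ is a graph factor of parameter $r$ for every $r>1$. An isomorphism $M'\to M$ is \emph{of class $\theta$} if it takes the polynomials of $M'$ into $H^\theta$. We prove:

\begin{thm}\label{t:main}
Let $M,M'$ be graph factors with parameters $r,r'$, and let $0<\theta,\theta'<1$. There is an isomorphism $M'\to M$ of class $\theta$ with inverse of class $\theta'$ if and only if either $r=r'=\infty$, or both are finite and
\[
\theta(r'-1)<r-1,\qquad \theta'(r-1)<r'-1 .
\]
\end{thm}

\begin{thm}\label{t:one}
If there is an isomorphism $M'\to M$ of class $1$, then $\Lambda(M')\subset\Lambda(M)$.
\end{thm}

\begin{cor}\label{c:main}
Let $\mathcal P$ have any depth.

(a) A graph factor has parameter $r_k$ if and only if, for each $\theta<1$, it is isomorphic to $M_k$ by a map which is of class $\theta$ in both directions.

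(b) Assume that $k\ge1$ or that some $\mu(v)$ is not an integer. Let $2\le n<\infty$ and let $\theta>0$ be arbitrary. There is an isomorphism $M_k\to L(\FF_n)$ of class $\theta$ if and only if
\[
\theta<\min\Bigl\{1,\ \frac{n-1}{2\delta^{-2k}(\delta-1)I}\Bigr\}.
\]
\end{cor}

The existence proof starts from the semi-finite description of $M_k$ in \cite{GJS11}. We cut the graph into small pieces by polar decompositions, in the manner of Dykema \cite{Dyk93,Dyk94}, while keeping track of regularity. The remaining difference between two graphs is then absorbed by an involution which exchanges a free generator with the fine structure of some others.

This involution is built from the flows of \cite{OAI}. The idea of steering a long word with free prefixes by a small cocycle is taken from there, as are the trace identity for the flow and the subsequent change of basis. A $C^*$-algebraic version appears in \cite{Shl26}. Those constructions are qualitative; here we need an exact exchange with sharp derivative bounds. Its iteration imitates the interleaving of digits in a Peano curve.

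The inequalities in Theorem \ref{t:main} are shown to be necessary by counting matrix approximations, in the spirit of Voiculescu's free entropy dimension and of \cite{Jun}. Theorem \ref{t:one} adapts the Fredholm index argument of Pimsner--Voiculescu and Connes \cite{PV,Con} to elements of finite energy. The $K$-theory of the underlying $C^*$-algebras was computed in \cite{HaP,Har17}.

We do not classify isomorphisms of class $\theta\ge1$ when the inclusion in Theorem \ref{t:one} holds. Nor do we claim that our isomorphisms respect the towers.

\section{Semicircular systems and their Sobolev spaces.}

\subsection{Systems.}
Let $(\MM,\Tr)$ be semi-finite, and let $D\subset\MM$ be a direct sum of type I$_\infty$ factors with a trace-preserving conditional expectation $E$. Let $p,p'\in D$ be finite projections. A \emph{loop} under $p$ is a $D$-semicircular element $s=psp$ with $E(sbs)=\Tr(pb)p$. An \emph{edge} between $p$ and $p'$ is a $D$-circular element $c=pcp'$ with
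\[
E(c^*bc)=\Tr(pb)p',\qquad E(cbc^*)=\Tr(p'b)p,\qquad E(cbc)=0\qquad(b\in D).
\]
A \emph{system} consists of $D$ and countably many loops and edges which are free over $D$ and generate $\MM$ with $D$.

We use the following standard facts \cite{Shl99}. Any subfamily is semicircular, with the same covariance formulas, over the algebra $P$ generated by $D$ and the other generators. In particular a loop under $p$ is a semicircular element free from $pPp$. Generators can be moved by partial isometries of $D$, split into blocks by projections of $D$, and reassembled. So, choosing a minimal projection $q_i$ in each summand of $D$, we may assume that there are $n_{ii}$ loops under $q_i$ and $n_{ij}$ edges between $q_i$ and $q_j$. These numbers and the traces $\Tr q_i$ determine the system. Put
\[
\chi=\sum_{i,j}n_{ij}\,[q_i]\otimes[q_j]-\sum_i[q_i]\otimes[q_i],
\]
a formal sum in the classes $[q_i]\in K_0(D)$.

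A loop $s$ with distribution function $F$ gives a Haar unitary $U(s)=\exp(2\pi iF(s))$ in its corner. We allow some loops to be marked as \emph{flat}. Give degree $0$ to $D$, and degree $1$ to each generator and its adjoint, with $U(s)$ in place of $s$ if $s$ is flat. Orthogonalizing the resulting filtration grades $L^2(\MM)$ and defines $\NN$ and $H^\theta$. In a free product decomposition of the system, the degree of a reduced word with homogeneous letters is the sum of their degrees. Put
\[
\EE_t(a)=\langle(1-e^{-t\NN})a,a\rangle .
\]
We say that $a\in\MM\cap L^2(\MM)$ has \emph{order} $\sigma\in(0,1]$ if $\EE_t(a)=O(t^{\sigma'})$ as $t\to0$ for all $\sigma'<\sigma$. Equivalently, $a\in H^{\sigma'}$ for all $\sigma'<\sigma$.

\begin{lem}\label{l:basic}
(a) For $0<\theta\le1$, both $\MM\cap H^\theta$ and the set of elements of order $\theta$ are $*$-algebras. They are stable under applying Lipschitz functions vanishing at $0$ to self-adjoint elements.

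(b) If $\theta<1$ and $a\in H^\theta$, then $\EE_t(a)=o(t^\theta)$.

(c) A function of bounded variation of a flat loop has order $1$.
\end{lem}

\begin{proof}
Send each generator $g$ that is not flat to $e^{-t}g+\sqrt{1-e^{-2t}}\,g'$, with $g'$ a free copy. For a flat loop, multiply $U(s)$ by a new free unitary in its corner with normalized trace $e^{-t}$. This defines an embedding $\alpha_t$ with $2\EE_t(a)=\|\alpha_t(a)-a\|_2^2$. So $\EE_t^{1/2}$ satisfies the Leibniz inequality and is controlled under Lipschitz functional calculus. Part (a) follows, since the squared $H^\theta$ seminorm is a constant times $\int_0^\infty t^{-\theta-1}\EE_t\,dt$ for $\theta<1$, and is $\sup_t\EE_t/t$ for $\theta=1$. Part (b) is dominated convergence. In (c) the Fourier coefficients in $U(s)$ are $O(1/|n|)$, so $\EE_t=O(t\log(1/t))$.
\end{proof}

\subsection{Graph factors.}\label{s:graph}
Let $\Gamma$ be a connected graph with positive weights $\mu$ on its vertices. We also write $\Gamma$ for its adjacency matrix, counting each loop once. We assume that one of the following holds:
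\begin{itemize}
\item[(i)] $\Gamma$ is finite and $(\Gamma\mu)(w)>\mu(w)$ for all $w$;
\item[(ii)] $\Gamma$ is an infinite principal graph and $\mu$ is a multiple of its Perron--Frobenius weight;
\item[(iii)] $\Gamma$ has one vertex and infinitely many loops.
\end{itemize}
In case (ii) the degrees are bounded and the weights are bounded below. Take the system with minimal projections $p_v$ of trace $\mu(v)$, multiplicities $\Gamma_{vw}$, and no flat loops. If $e\in D$ is a projection with $\Tr e=1$, we call $M=e\MM e$ a \emph{graph factor}. Its polynomials are the compressions by $e$ of polynomials in the system. We set
\[
r(M)=1+\langle(\Gamma-1)\mu,\mu\rangle,\qquad \Lambda(M)=\sum_v\mathbb Z\mu(v).
\]
It is known that $M$ is a II$_1$ factor isomorphic to $L(\FF(r(M)))$ \cite{Har13}. Moreover the $C^*$-algebra generated by the $p_v$ and the generators is simple; see \cite[Theorem A]{Har17} for (i) and \cite{HaP} for (ii).

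By \cite[\S\S2--4]{GJS11}, $M_k$ is of this form. The graph is the principal graph (the dual one for odd $k$), and the projection has trace $\delta^k$ before normalization. The span of the diagrams with at most $m$ strings on top is the space of polynomials of degree at most $m$. Since $\Gamma\mu=\delta\mu$, the parameter is $r_k$. One vertex with $n$ loops gives $L(\FF_n)$. Two adjacent vertices with two loops each give $r=1+(\mu(1)+\mu(2))^2$, so every real $r>1$ occurs.

\begin{lem}\label{l:copy}
Let $\Phi:M'\to M$ be of class $\theta\le1$, and let $\Gamma_0$ be a finite subgraph of $\Gamma'$. Up to conjugation by a partial isometry, an amplification of $\Phi$ takes the vertex projections and generators of $\Gamma_0$ to elements of $\MM\cap H^\theta$ supported under a finite projection of $D$.
\end{lem}

\begin{proof}
By simplicity, for each vertex $w$ there is a finite column $b_w$ of polynomials in $e'\MM'p_w'$ with $b_w^*b_w$ invertible under $p'_w$. Its polar part is $v_w=f_w(b_wb_w^*)b_w$ with $f_w$ Lipschitz and $f_w(0)=0$. Put these columns in disjoint sets of rows. The matrices $b_wb_w^*$ and $b_wgb_{w'}^*$, for $g$ a generator, have entries which are polynomials of $M'$. By Lemma \ref{l:basic}(a), the images of $v_wv_w^*$ and $v_wgv_{w'}^*$ lie in $H^\theta$.
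\end{proof}

\subsection{Three moves.}
Each of the following turns a system into another system for the same $\MM$.

\smallskip\noindent
(A) Let $s$ be a loop, flat or not, under a minimal projection $p$, and put $b=s$. Write $p=\sum p_i$, where the $p_i$ are spectral projections of $b$ for intervals, with prescribed traces. Adjoin the $p_i$ to $D$. Replace $s$ by flat loops $s_i$ under $p_i$, where $s_i$ is the increasing function of $bp_i$ with the semicircular law.

\smallskip\noindent
(B) Let $c=pcp'$ be an edge between inequivalent minimal projections, with $\Tr p\le\Tr p'$. Write $c=bv$ with $b=(cc^*)^{1/2}$, so that $vv^*=p$ and $v^*v\le p'$. Adjoin $v$ to $D$, and treat $b$ as in (A).

\smallskip\noindent
(C) Mark a loop under any finite projection as flat.
\smallskip

In (B), $b$ has density proportional to $x^{-1}\sqrt{(\beta_+^2-x^2)(x^2-\beta_-^2)}$ on $[\beta_-,\beta_+]$, where $\beta_\pm=\sqrt{\Tr p'}\pm\sqrt{\Tr p}$. The algebra generated by $p,p',c$ is $M_2(W^*(b))\oplus\mathbb C(p'-v^*v)$; compare \cite[\S4]{GJS11}. The projection $p'-v^*v$, if nonzero, is minimal in a new summand of $D$.

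\begin{lem}\label{l:moves}
(a) An element of order $\sigma$ for the new system has order $\sigma$ for the old one.

(b) The old generators are polynomials in the new $D$, the new generators, and Lipschitz functions of the new loops.

(c) The moves preserve $\chi$.
\end{lem}

\begin{proof}
For (c), in (A) the loop cancels the term $-[p]\otimes[p]$, and likewise each $s_i$ cancels $-[p_i]\otimes[p_i]$. In (B) the terms involved add up to $-([p']-[p])^{\otimes2}$ both before and after.

For (b), the density of $b$ is continuous and positive inside its support. At each end it is positive or vanishes like a square root. Hence the increasing map from $s_i$ to $bp_i$ is Lipschitz.

For (a), let $\hat\NN$ be the new number operator. By the L\"owner--Heinz inequality it suffices to show, for each $\sigma<1$, that
\begin{equation}\label{e:form}
\NN^\sigma\le C(1+\hat\NN).
\end{equation}

We first prove this on the algebra generated by the one generator being changed. Let $F$ be the distribution function of $b$ (with $b=s$ in (C)), and let $J\subset[0,1]$ be the interval corresponding to $p_i$. For $g\in L^2(J)$, consider the elements $g(F(b))$, $g(F(b))v$ and $v^*g(F(b))v$. Their new $H^1$ norm is the classical periodic $H^{1/2}$ norm of $g$.

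Put $X=s$, or $X=c+c^*$ in (B). If $g\in H^1_0(J)$, these elements are corners of $f(X)$, where $\|f\|_{H^1(\mathbb R)}\le C\|g\|_{H^1}$. The law of $X$ has a bounded density, apart from a possible isolated atom at $0$. By Jackson's theorem in $L^2$, $f(X)$ is within $C\|g\|_{H^1}/m$ of a polynomial of degree $m$. (If there is an atom, approximate $f(x)/x$ and multiply by $x$.) So our maps are bounded from $H_0^1(J)$ to $\operatorname{Dom}\NN^\beta$ for $\beta<1$.

For $\alpha<1/2$, the interpolation space $[L^2(J),H^1_0(J)]_\alpha$ is the classical space $H^\alpha(J)$ \cite{LM}, which contains the periodic $H^{1/2}$. It is mapped boundedly into $\operatorname{Dom}\NN^{\alpha\beta}$, and this gives \eqref{e:form}. If $s$ was already flat, use instead that extension by zero is bounded on $H^\alpha$ for $\alpha<1/2$.

In cases (A) and (B), write $\MM=P*_DQ$, where $P$ is generated by $D$ and the generator being changed, and $Q$ by $D$ and the others. On each space of reduced words, $\NN$ and $\hat\NN$ are sums of the corresponding operators on the letters. Thus
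\[
\NN^\sigma\le\sum_l(\NN^{(l)})^\sigma\le C\sum_l(1+\hat\NN^{(l)}).
\]
Letters from $Q$ have positive degree, so the number of letters is at most $2\hat\NN+1$, and \eqref{e:form} follows. In case (C), argue in the same way with reduced words in $Q$ and centered functions of $s$; the latter have positive new degree.
\end{proof}

\section{Changing the rank of a free group.}

Let $G$ be a free group with a given basis, and let $\sigma$ assign a weight in $[0,\infty]$ to each basis letter. Write $|g|_\sigma$ for the weighted length, and put
\[
\omega_\sigma(f)=\sum_g|\hat f(g)|^2\min(1,|g|_\sigma),\qquad f\in\ell^2(G).
\]
We write $\omega_t$ if all weights equal $t$. An automorphism of $L(G)$ is \emph{real} if it commutes with complex conjugation of Fourier coefficients. Auxiliary letters which are never moved will be called \emph{keys}.

\begin{lem}\label{l:swap}
Fix $m\ge1$. Let $\ell\ge2$, $L=(m+1)\ell$, and let $G$ be free on $x_0,\dots,x_m$, $z_1,\dots,z_m$ and $mL$ keys. There is a real automorphism $\Psi$ of $L(G)$ which fixes the keys, satisfies $\Psi^2=\mathrm{id}$, and has the following properties, with $C$ depending only on $m$.

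(a) $\Psi(z_j)$ is a word of length $2L$ in the keys and the $x_i$.

(b) $\|\Psi(x_i)-x_i\|_2^2\le C/\ell$.

(c) If $\sigma\le a$ on the keys and the $x_i$, and $\sigma\le b$ on the $z_j$, then
\[
\omega_\sigma(\Psi(x_i))\le C\log(2+1/a)\,(a+b/\ell).
\]
\end{lem}

\begin{proof}
\emph{The words.} Call the keys $k_{jn}$, $1\le j\le m$, $1\le n\le L$, and let $i(n)$ be the residue of $n$ modulo $m+1$. Put
\[
w_j=k_{j1}x_{i(1)}\cdots k_{jL}x_{i(L)},\qquad g_{jn}=k_{j1}x_{i(1)}\cdots k_{jn},\qquad J_{ji}=\sum_{n:\,i(n)=i}g_{jn}.
\]
The $g_{jn}$ and the $x_i$ form a basis of the group $G_0$ generated by the keys and the $x_i$. As in \cite{HP}, for $g$ in this basis write $\lambda(g)=c_g+c_{g^{-1}}^*$, where $c_g$ is the part of left multiplication in which no cancellation occurs. The $c_g$ have orthogonal ranges, and $1-c_g^*c_g$ projects onto the words beginning with $g^{-1}$. This splits the $(m+1)\times m$ matrix $J^*$ as $J_1+J_2$ with
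\[
L-1\le J_1^*J_1\le L,\qquad J_2J_2^*\le m\ell .
\]
Hence $K=\ell^{-1/2}J$ satisfies $C^{-1}\le KK^*\le C$. Choose $\gamma>0$ and $\rho<1$, depending only on $m$, so that $R=1-\gamma KK^*$ satisfies $0\le R\le\rho$. We consider matrices
\[
h=\ell^{-1/2}\sum_{n\ge0}\gamma_nK^*R^n,
\]
where $0\le\gamma_n\le\gamma$ and only finitely many $\gamma_n$ are nonzero. They have entries in $\mathbb RG_0$, and $\|h\|\le C\ell^{-1/2}$. If $\gamma_n=\gamma$ for $n<N$ and $\gamma_n=0$ otherwise, then $Jh=1-R^N$.

\emph{The flow.} Let $Q$ be a tracial von Neumann algebra, and let $S_1,\dots,S_m\in Q$ be skew-adjoint, of trace zero and of norm at most $\pi$. In $L(G_0)*Q$ write $g\cdot\xi=g\xi g^{-1}$, and extend this linearly in $g$. The algebras $gQg^{-1}$ are free. Let $\mathcal B$ be the algebra they generate, and let $\mathcal H=L^2(\mathcal B)\ominus\mathbb C$. Sorting reduced words by the conjugate of $Q$ containing their first letter shows that $\mathcal H$ is a multiple of the regular representation of $G_0$.

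Call $\eta=\sum_jc_j\cdot S_j$, with $c_j\in\mathbb RG_0$, a \emph{linear} element, and put $|\eta|=\|c\|_{\ell^2}$. The norm estimate for sums of free centered elements gives $\|\eta\|\le C|\eta|$ (see \cite[\S2]{OAI}).

Following \cite{OAI}, fix $Q$ and the keys and solve
\begin{equation}\label{e:flow}
\partial_tx_i=(h\cdot S)_i\,x_i ,
\end{equation}
where the words in $h$ are evaluated at the current $x_i$. This polynomial equation has a global, unitary, real-analytic solution.

The corresponding derivation of the algebraic free product is annihilated by the trace. Indeed, it preserves each $\mathcal Bg$, so only $\mathcal B$ matters. There it acts on each $gQg^{-1}$ as the commutator with a linear element. On any given word it is therefore a finite sum of derivations, each of which generates the conjugation of one free factor by unitaries from one free factor. Such conjugations preserve the trace. By analyticity, all moments are constant in $t$. So \eqref{e:flow} defines a group of automorphisms $\phi_t$ preserving each $\mathcal Bg$. We have
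\begin{equation}\label{e:disp}
\|\phi_1(x_i)-x_i\|_2\le C\ell^{-1/2},\qquad \partial_tw_j=(Jh\cdot S)_j\,w_j .
\end{equation}

\emph{Variations.} Let $Y\in Q$ be skew-adjoint of trace zero, and let $S'$ be another tuple like $S$. We claim that $\phi_1(x_i)$ changes in $L^2$ by at most
\begin{equation}\label{e:var}
C\|Y\|_2,\qquad C\ell^{-1/2}\|Y\|_2,\qquad C\ell^{-1/2}\|S'-S\|_2,\qquad C\rho^n
\end{equation}
when, respectively, one initial value $x_{i'}$ is replaced by $e^Yx_{i'}$, one key $k$ is replaced by $ke^Y$, $S$ is replaced by $S'$, or one $\gamma_n$ is changed.

Interpolate with a parameter $u\in[0,1]$, using $e^{uY}$ in the first two cases and line segments in the others. For each $(t,u)$, the keys and the $x_i$ generate a copy of $G_0$ which is free from $Q$ and gives the same $\mathcal B$. We use this copy in the estimates. The elements $\xi_i=(\partial_ux_i)x_i^{-1}$ lie in $\mathcal B$ and satisfy
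\[
\partial_t\xi_i=\partial_u(h\cdot S)_i+[(h\cdot S)_i,\xi_i].
\]
In particular they have trace zero. We must bound the part of $\partial_u(h\cdot S)$ caused by $\xi$.

Fix $j$ and write $g_n=g_{jn}$. Let $P_n^\pm$ project onto the reduced words whose first letter lies in some $gQg^{-1}$ with $g$ beginning with $g_n^{\pm1}$. For $\zeta\in\mathcal H$ write $g_n\cdot\zeta=\zeta_n'+\zeta_n''$, where $\zeta_n''=g_n\cdot P_n^-\zeta$. Then
\[
\zeta_n'\in P_n^+\mathcal H,\qquad \|\zeta_n'\|_2\le\|\zeta\|_2,\qquad \sum_n\|\zeta_n''\|_2\le\sqrt L\,\|\zeta\|_2 .
\]
Right multiplication by a linear element $\eta$ does not change the conjugate containing the first letter, except for producing scalars. Thus $\|P_n^+(\zeta\eta)\|_2\le\|\eta\|\,\|P_n^+\zeta\|_2$. It follows that, for $\xi,\zeta_n\in\mathcal H$ and linear $\eta_n$,
\begin{equation}\label{e:tri}
\Bigl|\sum_n\langle(g_n\cdot\xi)\eta_n,\zeta_n\rangle\Bigr|\le\|\xi\|_2\max_n\|\eta_n\|\Bigl(\sum_n\|P_n^+\zeta_n\|_2+\sqrt L\max_n\|\zeta_n\|_2\Bigr).
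\end{equation}
Taking adjoints gives the analogous bound with $\eta_n$ on the left.

With the keys fixed, $(\partial_ug_{n'})g_{n'}^{-1}=\sum_{n<n'}g_n\cdot\xi_{i(n)}$. Below, $\sum'$ runs over $n'>n$ with $i(n')=i$. For linear $\eta$, the variation of the operator $J_{ji}$ applied to $\eta$ is
\[
\sum_n[g_n\cdot\xi_{i(n)},\eta_n],\qquad \eta_n=\sum\nolimits'g_{n'}\cdot\eta,\qquad \|\eta_n\|\le C\sqrt\ell\,|\eta| .
\]
By \eqref{e:tri} with constant $\zeta_n$, its $L^2$ norm is at most $C\ell\|\xi\|_2|\eta|$. The variation of $J_{ji}^*$ applied to $\eta$ and paired with $\zeta\in\mathcal H$ is
\[
-\sum_n\langle[g_n\cdot\xi_{i(n)},\eta],\zeta_n\rangle,\qquad \zeta_n=\sum\nolimits'g_{n'}\cdot\zeta .
\]
Here $\|\zeta_n\|_2\le2\sqrt L\|\zeta\|_2$, and $\sum_n\|P_n^+\zeta_n\|_2\le\sum_{n,n'}\|P_n^+\zeta_{n'}''\|_2\le L\|\zeta\|_2$. So \eqref{e:tri} gives the same bound.

Both variations lie in $\mathcal H$, where the remaining factors of $K^*R^n$ act with at most their operator norms. Summing over the factors and over $n$, we find that $\xi$ contributes at most $C\|\xi\|_2$ to $\|\partial_u(h\cdot S)\|_2$.

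If the key $k_{jn}$ varies, then $(\partial_ug_{jn'})g_{jn'}^{-1}$ has the extra term $g_{jn}\cdot Y$ for $n'\ge n$. This adds a single commutator to each of the sums above, of $L^2$ norm at most $C\sqrt\ell\|Y\|_2|\eta|$. It contributes $C\ell^{-1/2}\|Y\|_2$. Varying $S$ contributes $h\cdot(S'-S)$, and varying $\gamma_n$ contributes $O(\rho^n)$. Gronwall's inequality now gives \eqref{e:var}.

\emph{The involution.} Put $v_j=z_jw_j^{-1}$. The keys, the $x_i$ and the $v_j$ form a basis of $G$. Take $S_j=\log v_j$ (the principal branch), and let $Q$ be the free product of $W^*(v_1,\dots,v_m)$ with $\mathbb C^2$. Let $\iota$ be the automorphism which inverts the $v_j$ and fixes $G_0$. Then $\iota\phi_1\iota=\phi_1^{-1}$.

Choose $\gamma_n=\gamma$ for $n<N$ and let $N\to\infty$. By \eqref{e:var}, the involutions $\phi_1\iota$ of $L(G)$ converge pointwise in $L^2$ to an involution $\Psi$. It is real, because $h$ and $S$ have real coefficients. By \eqref{e:disp}, (b) holds and $\Psi(w_j)=v_jw_j=z_j$. This gives (a).

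For (c), give $v_j$ the weight $b'=b+2La$. This can only increase lengths. As $\omega_\sigma$ is subadditive in $\sigma$, we may treat one letter at a time. If only one letter has a nonzero weight $t$, then $\omega_\sigma(f)\le C\|\pi(f)-f\|_2^2$. Here $\pi$ multiplies that letter by $e^Y$, where $Y\in\mathbb C^2$ is skew-adjoint of trace zero, $\tau(e^Y)=e^{-t}$, and $\|Y\|_2^2\le Ct$.

By \eqref{e:var}, each $x_i$ contributes $Ca$, and each of the $mL$ keys contributes $Ca/\ell$. The Fourier coefficients of the logarithm are $O(1/|n|)$, so $\|\pi(S_j)-S_j\|_2^2\le Cb'\log(2+1/b')$. Hence each $v_j$ contributes $C\ell^{-1}b'\log(2+1/b')$. Adding these proves (c).
\end{proof}

The next lemma allows such estimates to be composed. For a contraction $T$ on $L^2$, put $\EE_T(a)=\operatorname{Re}\langle(1-T)a,a\rangle$.

\begin{lem}\label{l:gen}
Let $P$ be a tracial von Neumann algebra and $\mathbb K$ a group with a length function $|\cdot|$. Let $T$ be a trace-preserving unital completely positive map on $P*L(\mathbb K)$ which preserves $P$ and acts on reduced words by
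\[
T(h_0b_1h_1\cdots b_nh_n)=e^{-\sum|h_l|}\,h_0T(b_1)h_1\cdots T(b_n)h_n .
\]
Let $u_i\in P$ be unitaries of trace zero with $\langle Tu_i,u_i\rangle$ real, and let $k_i,k_i',k_j''$ be a free family in $\mathbb K$. Then the $\tilde u_i=k_iu_ik_i'$ and the $k_j''$ are free Haar unitaries. For $f$ in the algebra they generate, $\EE_T(f)\le2\omega_\sigma(f)$, where
\[
\sigma(\tilde u_i)=\EE_T(u_i)+|k_i|+|k_i'|,\qquad \sigma(k_j'')=|k_j''| .
\]
\end{lem}

\begin{proof}
A reduced word $g$ in these letters expands as $h_0u_{i_1}^{\pm1}h_1\cdots u_{i_n}^{\pm1}h_n$ with $h_1,\dots,h_{n-1}\ne1$, and $(h_0,\dots,h_n)$ determines $g$. Hence $\langle Tg,g'\rangle=0$ for $g\ne g'$, while
\[
\langle Tg,g\rangle=\prod_l e^{-|h_l|}\prod_l\langle Tu_{i_l},u_{i_l}\rangle .
\]
Now use $1-\prod t_l\le\min(2,\sum(1-t_l))$ for $t_l\in[-1,1]$.
\end{proof}

\begin{prop}\label{p:rank}
For $\epsilon>0$ there is $n_0$ such that, whenever $n_0\le n\le n'<\infty$, there is an isomorphism $\Theta:L(\FF_{n'})\to L(\FF_n)$ satisfying
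\[
\omega_t(\Theta(y))=O(t^{(1-\epsilon)n/n'}),\qquad \omega_t(\Theta^{-1}(x))=O(t^{1-\epsilon})
\]
for all basis letters $y$ of $\FF_{n'}$ and $x$ of $\FF_n$.
\end{prop}

\begin{proof}
Assume $n<n'$ and $\FF_n\subset\FF_{n'}$. Set aside three letters $a_0,a_1,a_2$ of $\FF_n$. The elements $ga_0g^{-1}$, $g\in\langle a_1,a_2\rangle$, are free. Listed by length, the $N$-th has length $O(\log(N+1))$. These will be the keys. Let $G$ be the free group on the keys and the $n'-3$ other letters. It suffices to construct $\Theta$ on $L(G)$, fixing the keys, since it then extends by amalgamation with $L(\langle a_0,a_1,a_2\rangle)$.

From the other letters of $\FF_n$ form $A=\lfloor(n-3)/(m+1)\rfloor$ groups $X_i$ of size $m+1$. Divide the $n'-n$ extra letters into $B=\lceil(n'-n)/m\rceil$ nonempty groups $Z_i$ of size at most $m$. Index the groups modulo $A$ and $B$. If $m$ and then $n_0$ are large, $A/(A+B)>(1-\epsilon)n/n'$.

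For $j\ge j_0$, with $j_0$ large, put
\[
\ell_j=\lceil\exp((A+B)j^2-2ABj)\rceil .
\]
At stage $j$ we use the next unused keys; they have length $O(j^2)$ in $\FF_n$. For each $y\in X_j\cup Z_j$ put $\tilde y=k_yyk_y'$, with new keys $k_y,k_y'$. Let $\Psi_j$ be the involution of Lemma \ref{l:swap} with $\ell=\ell_j$, for the letters $\tilde y$ and further new keys. (If $Z_j$ is small, use only part of $X_j$.) It fixes all keys and all other letters.

Let $T$ be either a multiplier $g\mapsto e^{-|g|_\sigma}g$ with $\sigma\le\kappa$ on the keys of stage $j$, or one of the $\Psi_i$ with $i\ne j$. In both cases $\EE_T^{1/2}$ satisfies the Leibniz inequality. Let $\Phi$ be a product of $\Psi_i$'s with $i\ne j$. Write $\varepsilon(\cdot)$ and $\varepsilon'(\cdot)$ for the maxima over a group of $\EE_T(\Phi(y))$ and $\EE_T(\Phi\Psi_j(y))$. Apply Lemma \ref{l:gen} to the unitaries $\Phi(y)$, which have real coefficients, with $\mathbb K$ generated by the keys of stage $j$. With Lemma \ref{l:swap} this gives
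\begin{equation}\label{e:step}
\varepsilon'(X_j)\le\lambda\bigl(\varepsilon(X_j)+\kappa+\varepsilon(Z_j)/\ell_j\bigr),\qquad \varepsilon'(Z_j)\le\lambda\ell_j\bigl(\varepsilon(X_j)+\kappa\bigr),
\end{equation}
where $\lambda=C\log(2+1/\kappa)$. The other groups are unchanged.

Put $\Phi_k=\Psi_k\cdots\Psi_{j_0}$. Let $t\le e^{-(A+B)k^2}$, and let $T_t$ be the multiplier with weight $\infty$ on the extra letters, and weight $t$ times the length in $\FF_n$ on all others. Take $T=T_t$ or $T=\Psi_{k+1}$, and $\kappa=Ck^2e^{-(A+B)k^2}$, so that $\lambda=O(k^2)$. Let $\varepsilon_j$ refer to $\Phi=\Psi_k\cdots\Psi_{j+1}$, and set
\[
W_j=\sum_{j-A<i\le j}e^{Bi^2}\varepsilon_j(X_i)+\sum_{j-B<i\le j}e^{-Ai^2}\varepsilon_j(Z_i).
\]
The choice of $\ell_j$ gives
\[
e^{B(j-A)^2}/\ell_j\le Ce^{-Aj^2},\qquad e^{-A(j-B)^2}\ell_j\le Ce^{Bj^2}.
\]
So \eqref{e:step} yields $W_{j-1}\le C\lambda(W_j+e^{Bj^2}\kappa)$ for $j_0\le j\le k$. For both choices of $T$ we have $\varepsilon_k(X_i)\le e^{-(A+B)k^2+O(k)}$ and $\varepsilon_k(Z_i)\le2$. Hence $W_k\le e^{-Ak^2+O(k)}$, and for every $y$ in one of the groups,
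\begin{equation}\label{e:fwd}
\EE_T(\Phi_k(y))\le e^{-Ak^2+O(k\log k)} .
\end{equation}

For $T=\Psi_{k+1}$ the left side of \eqref{e:fwd} is $\frac12\|\Phi_{k+1}(y)-\Phi_k(y)\|_2^2$. Thus the $\Phi_k$ converge pointwise in $L^2$ to an embedding $\Theta$. Now take $T=T_t$, with $k$ as large as allowed. We obtain $\EE_{T_t}(\Theta(y))\le t^{A/(A+B)-o(1)}$. Letting $t\to0$ shows that $\Theta(y)$ does not involve the extra letters. The first estimate follows.

For $x\in X_i$, Lemma \ref{l:swap}(b) gives $\|\Phi_j^{-1}(x)-\Phi_{j-1}^{-1}(x)\|_2^2\le C/\ell_j$. So $\Phi_j^{-1}(x)$ converges to some $\xi$, and $\Theta(\xi)=\lim\Phi_j(\Phi_j^{-1}(x))=x$. Hence $\Theta$ maps onto the required algebra.

To estimate $\xi$, let $T$ be the multiplier with weight $t$ times the length in $\FF_{n'}$. Let $k$ be the last stage with $\ell_k\le1/t$. Then $k=O(\sqrt{\log(1/t)})$, and we may take $\kappa=Ct\log(1/t)$. Apply \eqref{e:step} successively to $\Phi_j^{-1}=\Psi_{j_0}\cdots\Psi_j$. The quantity
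\[
\kappa+\max_i\varepsilon(X_i)+\max_i\varepsilon(Z_i)/\ell_j
\]
grows by a factor at most $C\lambda$ at each stage. So $\EE_T(\Phi_k^{-1}(x))\le(C\lambda)^k\kappa=t^{1-o(1)}$. Since $\|\xi-\Phi_k^{-1}(x)\|_2^2\le C/\ell_{k+1}\le Ct$, the second estimate follows.
\end{proof}

\section{Construction of the isomorphisms.}

\subsection{Cutting the graph.}\label{s:cut}
Let $M=e\MM e$ be a graph factor, and let $m_v$ be the rank of $e$ at $v$. Choose a generator $g$ joining vertices $1$ and $2$, possibly equal, with $\mu(1)\le\mu(2)$. Since $\Gamma\mu>\mu$, there is another generator $g'$ at the vertex $2$.

Let $d$ be a large multiple of $\sum m_v$. There are step functions $N_v:[0,1]\to\mathbb N$ such that
\[
\int N_v=d\mu(v),\qquad |N_v-d\mu(v)|\le C,\qquad \sum_vm_vN_v=d,\qquad N_1\le N_2,
\]
where $C$ and the number of steps of each $N_v$ are bounded independently of $d$. To see this, let $V_0$ consist of $1$, $2$ and the support of $e$. In $\mathbb R^{V_0}$ consider the affine subspace $\sum m_vn_v=d$, imposing also $n_1=n_2$ if $\mu(1)=\mu(2)$. Its integer points form a translate of a fixed lattice of full rank. So $d\mu|_{V_0}$ is a convex combination of boundedly many integer points at bounded distance from it. Outside $V_0$, use the two integers nearest to $d\mu(v)$. For large $d$ we have $N_v\ge2$ and $\Gamma N>N$ everywhere.

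Partition $[0,1]$ into intervals, called \emph{types}, on which the $N_v$ are constant; write $N_v^i$ for the value on type $i$. In case (ii), do this at first only for $v$ in a finite ball. A \emph{piece} of type $i$ will be a minimal projection whose trace is $1/d$ times the length of that interval. Our goal is to divide each $p_v$ into $N_v^i$ pieces of each type $i$, with all pieces of one type equivalent in $D$. At any time, $p_v$ is the sum of $n_v^i$ pieces of each type and a \emph{remainder}.

First apply (A) or (B) to $g$. This divides $p_1$ completely, and creates $N_1^i$ \emph{initial} pieces of type $i$ under $p_2$.

A \emph{strip} to $w$ is an unused block of a generator between a piece and the remainder of $p_w$. Applying (B) to a strip splits off from that remainder one piece equivalent to the given one. Every new piece has a strip along each edge at its vertex, other than $g$. So, as long as $p_w$ has a remainder, the number of strips of type $i$ to $w$ is
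\begin{equation}\label{e:strips}
(\Gamma n^i)(w)-n_w^i .
\end{equation}

Let $g'$ join $2$ to $v$. Choose a piece $f_i\le p_v$ of each type, creating it from a strip of $g'$ if $v\notin\{1,2\}$. Apply (B) to the blocks of $g'$ between $f_i$ and the initial pieces of type $i$ not yet equivalent to it. Now all pieces of one type are equivalent, and they remain so. Next choose or create in the same way a second piece $f_i'\le p_v$ of each type. All but boundedly many of the blocks of $g'$ between the initial pieces and the $f_j'$ are still unused, and no later move will use them. Thus for every pair of types there are at least $d/C$ \emph{spare} blocks, which are not flat.

Now use strips for as long as possible within a finite connected set of vertices containing $1,2,v$, never exceeding $N_w^i$. Fix a type, and call $w$ unfinished if $n_w^i<N_w^i$. By \eqref{e:strips}, at the end $n_w^i\ge(\Gamma n^i)(w)$ for every unfinished $w$ in the set. By connectedness, $n_w^i\ge1$ throughout the set. Two unfinished vertices of the set, distinct or not, cannot be adjacent: adding their inequalities would show that they meet no other edge within the set. Since $\Gamma N>N$, an unfinished vertex cannot have only finished neighbours. So every vertex whose neighbours all lie in the set is finished.

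Let $q_i$ be a piece of type $i$ and $q=\sum q_i$. Once the support of $e$ is finished, $[e]=d[q]$ in $K_0(D)$. By Lemma \ref{l:moves}(c), the multiplicities between pieces are
\begin{equation}\label{e:mult}
n_{ij}=\langle(\Gamma-1)n^i,n^j\rangle+\begin{cases}1,&i=j,\\0,&i\ne j.\end{cases}
\end{equation}

\subsection{The finite-depth case.}
Suppose $r\le r'<\infty$, and that the inequalities of Theorem \ref{t:main} hold. Cut both graphs completely, with the same $d$ and the same types. The number of types is bounded independently of $d$. We can identify the two resulting algebras $D$, and by \eqref{e:mult}
\[
n_{ij}=d^2(r-1)+O(d),\qquad n_{ij}'=d^2(r'-1)+O(d).
\]
For a set $\mathcal I$ of types, a loop under $q_{\mathcal I}=\sum_{i\in\mathcal I}q_i$ has multiplicity matrix $1_{\mathcal I\times\mathcal I}$. The matrices with $|\mathcal I|\le2$ form a basis of the symmetric integer matrices. So we can pass from $(n_{ij})$ to $(n_{ij}')$ in a bounded number of steps. One step adds $\lfloor d^2(r'-r)\rfloor$ loops under $q$. Each of the others adds or removes $O(d)$ loops under some $q_{\mathcal I}$.

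For each step, assemble four loops under the relevant projection from spare blocks, and make them flat by (C). Do this in both systems. We regard their unitaries as two pairs of keys. From now on, orders refer to these two systems.

Let $\mathcal X_0$ be the family of all generators of the first system other than the keys. They have order $1$, by Lemma \ref{l:basic}(c). We forget which of them are flat and reassemble their blocks freely; this does not affect orders. We construct families $\mathcal X_1,\mathcal X_2,\dots$, one for each step. Each of them forms a system together with $D$ and the keys.

Consider a step under a projection $p$. From the current family assemble $a=d^2(r-1)+O(d)$ loops $s_1,\dots,s_a$ under $p$; they are to be replaced by $a'$ loops. Choose free families $k_i,k_i'$ and $l_j,l_j'$ in the groups generated by the first and second pair of keys. Put $\tilde u_i=k_iU(s_i)k_i'$. These are free Haar unitaries. Proposition \ref{p:rank}, used in one direction or the other, gives free Haar generators $\tilde u_1',\dots,\tilde u_{a'}'$ of the same algebra. Define the new loops $s_j'$ by
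\[
\tilde u_j'=l_jU(s_j')l_j' .
\]

Suppose that the $s_i$ have order $\sigma$. They lie in the algebra generated by $D$, $\mathcal X_0$ and the keys of earlier steps. So Lemma \ref{l:gen} applies in $p\MM p$, with $T=e^{-t\NN}$ and the first pair of keys. Its reality hypothesis holds because $T$ is a positive operator. It shows that the $\tilde u_j'$ have order $\sigma\vartheta$, where $\vartheta=(1-\epsilon)\min(1,a/a')$. Now $s_j'$ is a function of bounded variation of $l_j^{-1}\tilde u_j'l_j'^{-1}$. A second use of Lemma \ref{l:gen}, with the second pair of keys, shows that $s_j'$ has order $\sigma\vartheta$.

The last family has the multiplicities of the second system with its keys removed. This gives a trace-preserving isomorphism $\Phi:\MM'\to\MM$ which matches the algebras $D$ and the keys. Since $[e]=[e']=d[q]$, we may assume that $\Phi(e')=e$.

As $d\to\infty$, the ratio $a/a'$ tends to $(r-1)/(r'-1)$ in the first kind of step, and to $1$ in the others. Taking $\epsilon$ small and $d$ large, all generators of the second system are sent to elements of order greater than $\theta$. By Lemmas \ref{l:basic}(a) and \ref{l:moves}(b), so are the original polynomials of $M'$. By Lemma \ref{l:moves}(a), their images lie in the original space $H^\theta$ of $M$.

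Each step is symmetric in the old and new loops, and the family after a step lies in the algebra generated by $D$, the last family and the keys of later steps. So the same argument can be run backwards in the second system, with the factors $(1-\epsilon)\min(1,a'/a)$. It shows that $\Phi^{-1}$ is of class $\theta'$.

\subsection{The infinite-depth case.}
Suppose $r=\infty$, and run \S\ref{s:cut} on larger and larger balls. At the outset, choose one of the flat loops under each $q_i$. These generate a diffuse abelian algebra $\mathcal A=W^*(s_0)$ under $q$, where $s_0$ is semicircular and is a piecewise increasing function of the chosen loops. Whenever the types need refining, apply (A) to the chosen loops. Thus all later $q_i$ are spectral projections of $s_0$ for intervals, and we identify $\mathcal A$ with $L^\infty[0,1]$ accordingly.

Once the first ball is finished, blocks between pieces, other than the chosen loops, are only subdivided and never used. Move them under $q$. They are semicircular over $\mathcal A$, and each one covers a rectangle in $[0,1]^2$ together with its reflection.

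The number of blocks covering a point tends to infinity uniformly. In case (iii) this is clear. In case (ii), the entries of $(\Gamma-1)n^i$ are nonnegative by \eqref{e:strips}. They are at least $1$ at each vertex which is finished along with its neighbours. So the claim follows from \eqref{e:mult}.

Enumerate the blocks, and let $s_n$ agree over each point with the $n$-th block covering that point. Each $s_n$ is a finite sum of sub-blocks, and each block is a finite sum of compressions of the $s_n$. Thus $s_0,s_1,\dots$ is a free semicircular family generating $q\MM q$, and $M=M_d(q\MM q)$.

By Lemmas \ref{l:basic} and \ref{l:moves}(a), the matrix units, the $s_n$, and all functions of bounded variation of $s_0$ have order $1$ in the original system. By Lemma \ref{l:moves}(b), every polynomial of $M$ is obtained from these elements by algebraic operations and Lipschitz functional calculus.

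If also $r'=\infty$, do the same for $M'$ with the same $d$, and match the matrix units and the $s_n$. The resulting isomorphism is of class $\theta$ in both directions for all $\theta<1$. This completes the existence part of Theorem \ref{t:main}.

\section{Obstructions.}

For an oriented edge $\epsilon$ from $v$ to $w$, let $c_\epsilon=p_vc_\epsilon p_w$ be the corresponding generator, with $c_{\bar\epsilon}=c_\epsilon^*$. For a loop, $\bar\epsilon=\epsilon$. We identify $L^2(\MM)$ with the Fock space spanned by the Wick words in the $c_\epsilon$.

\subsection{Counting matrices.}

\begin{lem}\label{l:gap}
If $\Gamma$ is finite, there is $c>0$ such that $\sum_\epsilon\|c_\epsilon\xi-\xi c_\epsilon\|^2\ge c\|\xi\|^2$ for all $\xi\in\bigoplus_vp_vL^2(\MM)\otimes L^2(\MM)p_v$.
\end{lem}

\begin{proof}
Write $c_\epsilon=\ell_\epsilon+\ell_{\bar\epsilon}^*$, where $\ell_\epsilon$ is the left creation operator, and put $\pi_\epsilon=\ell_\epsilon-\ell_{\bar\epsilon}^*$. Then
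\[
\operatorname{Re}\sum_\epsilon\pi_\epsilon^*c_\epsilon=\sum_\epsilon(\ell_\epsilon^*\ell_\epsilon-\ell_\epsilon\ell_\epsilon^*)\ge\sum_w\bigl((\Gamma\mu)(w)-\mu(w)\bigr)p_w .
\]
Since $\pi_\epsilon^*=-\pi_{\bar\epsilon}$, the operator $\xi\mapsto\sum\pi_\epsilon^*\xi c_\epsilon$ is skew-adjoint. Therefore
\[
\operatorname{Re}\sum_\epsilon\langle c_\epsilon\xi-\xi c_\epsilon,\pi_\epsilon\xi\rangle\ge\min_w\bigl((\Gamma\mu)(w)-\mu(w)\bigr)\|\xi\|^2 .
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{prop}\label{p:ent}
If $r<\infty$ and there is an isomorphism $M'\to M$ of class $\theta\in(0,1)$, then $r'<\infty$ and $\theta(r'-1)<r-1$.
\end{prop}

\begin{proof}
Let $\Gamma_0=\Gamma'$ if this graph is finite, and otherwise let $\Gamma_0$ be a finite subgraph specified below. By Lemma \ref{l:copy}, we may regard its vertex projections and generators as a tuple $y$ of elements of $f\MM f\cap H^\theta$. Here $f\in D$ is a finite projection, which we take to dominate all the $p_v$. Let $x$ be the tuple of generators of $\Gamma$.

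Represent $fDf$ on a finite-dimensional space, with $p_v$ of rank $\lfloor N\mu(v)\rfloor$, and use the norm $\|a\|_2^2=\operatorname{tr}(a^*a)/N$. Let $\mathbb V$ be the real space of matrix tuples of the same shape as $x$. Let $G$ be the group of unitaries commuting with $fDf$; it is a product of unitary groups, one for each vertex. Then
\[
\dim\mathbb V-\dim G=(r-1+o(1))N^2 .
\]
Define $\mathbb V'$ and $G'$ similarly for $\Gamma_0$. Constants $C$ below depend neither on $N$ nor on the small parameters $\varepsilon,t$.

We use Szarek's estimates \cite{Sza}. A unitary group or Stiefel manifold of dimension $\mathsf d$ is covered by $(C/\varepsilon)^{\mathsf d}$ balls of radius $\varepsilon$ in operator norm. A $\|\cdot\|_2$-ball of radius $\varepsilon$ in $G$ has Haar measure at most $(C\varepsilon)^{\dim G}$. We also use that the Gaussian density on $\mathbb V$ or $\mathbb V'$ is at most $e^{CN^2}$ divided by the volume of the unit ball.

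\emph{Many orbits.} Gaussian tuples in $\mathbb V'$ are bounded in norm and approximate $y$ in moments, with probability tending to $1$. If $\Gamma'$ is infinite, they extend to its other edges by independent Gaussian matrices. Matrix approximations of a corner of a II$_1$ factor extend to the whole factor. So there is a set $\mathcal G_N\subset\mathbb V'$, of probability tending to $1$, with the following property. For each $Y\in\mathcal G_N$ there is a bounded $X(Y)\in\mathbb V$ such that $fDf$, $X(Y)$ and a unitary conjugate of $Y$ approximate $(fDf,x,y)$ in moments, uniformly as $N\to\infty$. Here and below $Y$ is understood to include its vertex projections.

Covering an orbit by balls shows that its $\varepsilon$-neighbourhood has Gaussian measure at most $e^{CN^2}\varepsilon^{(R-o(1))N^2}$, where $R=r'-1$ if $\Gamma'$ is finite. Hence, for large $N$, the set $\mathcal G_N$ contains $K$ tuples whose $G'$-orbits are $\varepsilon$-separated, with
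\begin{equation}\label{e:low}
\log K\ge N^2(R\log(1/\varepsilon)-C).
\end{equation}

If $r'=\infty$, then $R$ can be made arbitrarily large. In case (iii), take many loops. In case (ii), let $\Gamma_0$ be the ball of radius $l+1$. For $w$ at depth $l+1$, let $\nu(w)=(\Gamma_0\mu')(w)$. The unitary at $w$ matters only on a subspace of dimension at most $\nu(w)N$, so we may cover a Stiefel manifold in place of the unitary group. This gives \eqref{e:low} with
\[
R=\langle(\Gamma_0-1)\mu',\mu'\rangle+\sum_w(\mu'(w)-\nu(w))_+^2 .
\]
The terms involving such a $w$ add up to at least $\nu(w)\min(\nu(w),\mu'(w))$. So each edge from $v$ at depth $l$ to $w$ may be credited with $\mu'(v)\min(\mu'(v),\mu'(w))$. Each $v$ at depth $l$ then contributes a nonnegative amount: either one of these credits equals $\mu'(v)^2$, or the total is $(\delta-1)\mu'(v)^2$. Hence $R\ge(\delta-1)\sum\mu'(v)^2$, summed over depths less than $l$, and this tends to infinity with $l$.

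\emph{Large disjoint sets.} By Lemma \ref{l:basic}(b), we can choose $\varepsilon_0=o(t^{\theta/2})$, positive, with $\|\alpha_t(y)-y\|_2\le\varepsilon_0$. Fix $t$ and a tuple $P$ of polynomials over $fDf$ with $\|P(x)-y\|_2\le\varepsilon_0$. Then $\|P(\alpha_t(x))-y\|_2\le2\varepsilon_0$.

Let $\Omega(Y)$ be the set of $Z$ in a fixed large ball of $\mathbb V$ such that $P(Z)$ is within $3\varepsilon_0$ of a unitary conjugate of $Y$. It is $G$-invariant. If $\Omega(Y)$ meets $\Omega(Y')$, some unitary carries $Y$ to within $6\varepsilon_0$ of $Y'$. Compressing it by the vertex projections and taking polar parts shows that the $G'$-orbits of $Y$ and $Y'$ are within $C\varepsilon_0$. So if $\varepsilon$ is a large constant times $\varepsilon_0$, the $K$ sets $\Omega(Y)$ are disjoint.

By asymptotic freeness \cite{Voi}, for Gaussian $X'\in\mathbb V$ the tuple $e^{-t}X(Y)+\sqrt{1-e^{-2t}}X'$ lies in $\Omega(Y)$ with probability tending to $1$. Thus the part of $\Omega(Y)$ within $C\sqrt t$ of $X(Y)$ has volume at least $e^{-CN^2}t^{\dim\mathbb V/2}$ times that of the unit ball.

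Consider the form $u\mapsto\|[u,X(Y)]\|_2^2$ on the commutant of $fDf$. Its eigenvalue distribution converges to the spectral distribution of the form in Lemma \ref{l:gap}. So all but $o(N^2)$ of its eigenvalues exceed a positive constant. Hence the $u\in G$ which move $X(Y)$ by at most $C\sqrt t$ lie within $C'\sqrt t$ of a subspace of dimension $o(N^2)$. They are covered by $e^{o(N^2)}$ balls of radius $2C'\sqrt t$, and have Haar measure at most $e^{CN^2}t^{\dim G/2}$.

It follows that $\Omega(Y)$ contains at least $e^{-CN^2}t^{-\dim G/2}$ disjoint translates of the part just considered. Comparing volumes gives $\log K\le N^2((r-1)\log t^{-1/2}+C)$ for large $N$. With \eqref{e:low}, we get
\[
R\log(1/\varepsilon)\le(r-1)\log t^{-1/2}+C .
\]
Since $\varepsilon=o(t^{\theta/2})$, this forces $\theta R<r-1$.
\end{proof}

Applying Proposition \ref{p:ent} to an isomorphism and its inverse completes the proof of Theorem \ref{t:main}.

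\subsection{Projections of finite energy.}

\begin{prop}\label{p:index}
Every projection $p\in\MM\cap H^1$ has $\Tr p\in\Lambda(M)$.
\end{prop}

\begin{proof}
Let $\mathcal F_v=L^2(\MM)p_v$. For $\epsilon$ from $v$ to $w$, let $r_\epsilon:\mathcal F_v\to\mathcal F_w$ be the right creation operator. The row
\[
U_w=\mu(w)^{-1/2}(r_\epsilon)_{\epsilon\to w}
\]
is an isometry, and $1-U_wU_w^*$ is the projection $P_w$ onto $L^2(D)p_w$. Right multiplication by $c_\epsilon$ is $r_\epsilon+r_{\bar\epsilon}^*$. It commutes with left multiplication by $p$, so
\begin{equation}\label{e:cancel}
p^\perp r_\epsilon p=-p^\perp r_{\bar\epsilon}^*p .
\end{equation}

For a Wick word $a$, the commutator $[r_\epsilon^*,a]$ is a sum of rank-one operators, one for each way of writing $a=a'\otimes c_\epsilon\otimes a''$. These are orthogonal in the Hilbert--Schmidt inner product. Therefore
\[
\sum_\epsilon\|[r_\epsilon^*,a]\|_{HS}^2=\langle\NN a,a\rangle
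\]
for polynomials $a$. Testing against polynomial vectors extends this to $a\in\MM\cap H^1$.

Let $V_w=pU_wp$, regarded as an operator between the ranges of $p$. Then
\begin{align*}
\operatorname{tr}(1-V_w^*V_w)&=\mu(w)^{-1}\sum_{\epsilon\to w}\|p^\perp r_\epsilon p\|_{HS}^2,\\
\operatorname{tr}(1-V_wV_w^*)&=\operatorname{tr}(pP_wp)+\mu(w)^{-1}\sum_{\epsilon\to w}\|p^\perp r_\epsilon^*p\|_{HS}^2 .
\end{align*}
Both are finite, so the second minus the first is an integer $m_w$, the Fredholm index of $V_w^*$. Multiply by $\mu(w)$ and sum over $w$. All series converge absolutely, and the Hilbert--Schmidt terms cancel by \eqref{e:cancel}. We obtain
\[
\sum_w\mu(w)m_w=\sum_w\mu(w)\operatorname{tr}(P_wpP_w)=\Tr E(p)=\Tr p .
\]
Since the weights are bounded below, only finitely many $m_w$ are nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:one} and Corollary \ref{c:main}]
Given an isomorphism $M'\to M$ of class $1$, Lemma \ref{l:copy} provides a projection in $\MM\cap H^1$ of trace $\mu'(w)$ for each vertex $w$. Proposition \ref{p:index} gives Theorem \ref{t:one}.

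Part (a) of the corollary follows from Theorem \ref{t:main}. In (b) the hypothesis says that $\Lambda(M_k)\not\subset\mathbb Z$, so Theorem \ref{t:one} excludes $\theta\ge1$. For $\theta<1$, necessity is Proposition \ref{p:ent}, and sufficiency is Theorem \ref{t:main} with $\theta'$ small.
\end{proof}

\subsection{Some examples.}

\subsubsection{Consecutive factors in the tower.}
In finite depth, $r_{k+1}-1=\delta^{-2}(r_k-1)$. So for any $\theta>0$, there is an isomorphism $M_k\to M_{k+1}$ of class $\theta$ if and only if $\theta<\delta^{-2}$. In infinite depth there is a single isomorphism which is of every class $\theta<1$ in both directions.

\subsubsection{Kac algebras of dimension $4$.}
Here $\delta=2$ and $I=4$, so $r_1=3$ and $\Lambda(M_1)=\frac12\mathbb Z$. For each $\theta<1$, the isomorphism $M_1\cong L(\FF_3)$ of \cite{GJS11} can be replaced by one of class $\theta$ in both directions, and this is false for every other $L(\FF_n)$. No isomorphism $M_1\to L(\FF_3)$ is of class $1$.

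\end{document}
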